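\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\title{Sharp decay rates for damped waves on the torus in terms of the regularity of the damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\maketitle

\begin{abstract}
Every nonzero damping of H\"older class $s\ge(\sqrt5-1)/2$ on the two-torus is shown to give energy decay at rate $t^{-(s+2)/(s+3)}$, which is optimal in that class. No invariance, derivative bound or geometric condition is assumed. In particular every smooth damping gives the rate $t^{-1+\e}$. For damping invariant in one direction the sharp rate holds for all $s\ge0$. Without invariance it fails for small $s$: there is a H\"older continuous damping with decay slower than $t^{-2/3}$. On the other hand, every bounded damping which is bounded below on an open set improves on $t^{-1/2}$ by a power of $t$.
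\end{abstract}

\section{Introduction}
Write $\T=\Rb/2\pi\Zb$ and $z=(x,y)\in\T^2$. Throughout, the damping $W\in L^\infty(\T^2)$ is nonnegative and not almost everywhere zero. Consider
$$
\p_t^2v-\Delta v+W\p_tv=0,\qquad (v,\p_tv)|_{t=0}=(v_0,v_1),
$$
with energy $E(t)=\frac12\int|\nabla v|^2+|\p_tv|^2$. This paper asks how the regularity of $W$ determines the exponents $\alpha$ for which all solutions satisfy
\begin{equation}\label{decay}
E(t)^{1/2}\le C(1+t)^{-\alpha}\left(\|v_0\|_{H^2}+\|v_1\|_{H^1}\right).
\end{equation}
Regularity is measured in the classes $\Cc^0=L^\infty$ and $\Cc^{s}=C^{m,\mu}$, where $s=m+\mu$, $m$ is a nonnegative integer and $0<\mu\le1$.

For smooth damping, Kleinhenz \cite{Kle19b} obtained $\alpha=4/5-\e$ when $W$ depends only on $x$ and is positive outside a strip. The exponent can be raised to $1-\e$, and both hypotheses can be dropped.

\begin{theorem}\label{smooth}
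If $W\in C^\infty(\T^2)$, then \eqref{decay} holds with $\alpha=1-\e$ for every $\e>0$.
\end{theorem}

For invariant damping there is a sharp result at every level of regularity.

\begin{theorem}\label{invariant}
If $s\ge0$ and $W(x,y)=W(x)\in\Cc^s$, then \eqref{decay} holds with $\alpha=\frac{s+2}{s+3}$.
\end{theorem}

The main result, which contains Theorem \ref{smooth}, removes the invariance. Set $s_*=(\sqrt5-1)/2=0.618\ldots$

\begin{theorem}\label{main}
Let $s\ge0$ and $W\in\Cc^s(\T^2)$. If $s=0$, assume also that $W$ is bounded below by a positive constant on some ball.
\begin{enumerate}
\item If $s\ge s_*$, then \eqref{decay} holds with $\alpha=\frac{s+2}{s+3}$.
\item If $s<s_*$, then \eqref{decay} holds with some $\alpha>\frac1{2-s}$, which may depend on $W$.
\end{enumerate}
\end{theorem}

It is natural to expect that part 1 extends to all $s\ge0$. This is false.

\begin{theorem}\label{counter}
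There is a damping $W\in\Cc^{1/2000}(\T^2)$, positive on a strip, for which \eqref{decay} fails with $\alpha=\frac23-\frac1{3000}$.
\end{theorem}

\noindent\textbf{Remarks}
\begin{itemize}
\item The exponent $\frac{s+2}{s+3}$ is optimal in $\Cc^s$. No larger one works for $W=(|x|-\sigma)_+^s$ near $[-\sigma,\sigma]$, by \cite{Kle19a} and, when $s=0$, by Nonnenmacher's appendix to \cite{AL14}. Theorem \ref{smooth} is optimal up to the $\e$, since $\alpha>1$ is impossible if a geodesic misses $\supp W$ \cite[Theorem 2.5]{AL14}.
\item Theorem \ref{invariant} gives $\alpha=2/3$ for every bounded invariant damping. In \cite{Kle19b} this rate required $W$ to be a sum of squares of $W^{9,\infty}$ functions, for which Theorem \ref{invariant} gives $11/12$.
\item The best exponent for general $\Cc^s$ damping with $s<s_*$ is not determined here. Theorems \ref{main} and \ref{counter} place the threshold for the rate $\frac{s+2}{s+3}$ between $1/2000$ and $s_*$. The numbers in Theorem \ref{counter} have not been optimized.
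\end{itemize}

Anantharaman and L\'eautaud \cite{AL14} derived \eqref{decay} with $\alpha=1/2$ from Schr\"odinger observability, which holds on $\T^2$ for every $W$ considered here \cite{Mac10,BZ12,BZ19}. They asked whether this rate is optimal. Deng \cite{Den26} recently improved it to $o(t^{-1/2})$ for every bounded damping. Theorem \ref{main} gives a gain of a power whenever $W$ is bounded below on a ball.

Rates close to $1/t$ go back to Burq and Hitrik \cite{BH07} in the invariant case and to \cite{AL14} in general. These require a derivative bound such as $|\nabla W|\le CW^{1-\e}$ with $\e$ small, and were refined in \cite{Kle25}. Such bounds exclude damping vanishing like $e^{-1/x}\sin^2(1/x)$, an example left open in \cite{AL14}. It is proposed in \cite{Kle19b} as a test of whether the rate is governed by regularity or by the derivative bound. By Theorem \ref{smooth}, regularity is enough.

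The exponent $\frac{s+2}{s+3}$ was obtained by Stahn \cite{Sta17} for constant damping on a strip, and by Datchev and Kleinhenz \cite{DK20} for damping comparable to $(|x|-\sigma)_+^s$. Faster rates for damped sets of special shape, under derivative bounds, are studied in \cite{Sun23,Kle25,DKP25,AK26}. Decay slower than $t^{-2/3}$ was known for unbounded damping \cite{KW22}. Theorem \ref{counter} appears to be the first bounded example.

\subsection{Outline of Proof}
For $q>0$ set
$$
V=qW,\qquad H=\Delta+q^2,\qquad P=-H+iV.
$$
By the theorem of Borichev and Tomilov \cite{BT10}, in the form given in \cite[Proposition 2.4]{AL14}, $P$ is invertible and \eqref{decay} with $\alpha=1/(1+\kappa)$ is equivalent to
\begin{equation}\label{resolvent}
\|P^{-1}\|_{L^2\to L^2}\le Cq^{\kappa}\quad\text{for all large }q.
\end{equation}
Unmarked norms are $L^2$ norms, and $A\ls B$ means $A\le CB$ with $C$ independent of $q$. The imaginary part of $\langle Pu,u\rangle$ gives the usual damping estimate
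\begin{equation}\label{damp}
\int V|u|^2\le\|Pu\|\|u\|,
\end{equation}
which also holds with $P^*$ in place of $P$.

Section \ref{onedsec} proves Theorem \ref{invariant}. Starting at a maximum of a one dimensional quasimode, one moves to the right until a prescribed mass of $V$ has been passed. On that interval the quasimode is almost a free wave, so it is small only on a small set. Regularity prevents the mass of $V$ from concentrating on that set.

Section \ref{mainsec} proves Theorem \ref{main} by applying this argument to one Fourier mode along a trapped direction. The work is to show that the other modes cannot cancel this one where the damping lives. Section \ref{countersec} shows that for rough damping such cancellation does occur, and proves Theorem \ref{counter}. Appendix \ref{app} records two facts about nonnegative functions in $\Cc^s$.

\section{Proof of the invariant estimate, Theorem \ref{invariant}}\label{onedsec}
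In this section and the next, $\delta=q^{-1/(s+2)}$.

\begin{lemma}\label{sublevel}
Let $a\in H^2(\T)$, $\beta\in\Rb$ and $A=\max|a|=|a(x_0)|>0$. Suppose $I=[x_0,x_1]$ has length at most $2\pi$ and $\int_I|a''+\beta a|\le A/100$. Then for all $X>0$
$$
|\{x\in I:|a(x)|\le XA\}|\le10X|I|.
$$
\end{lemma}
\begin{proof}
Assume $X\le1/10$, as otherwise there is nothing to prove, and normalize so that $a(x_0)=A=1$. Then $b=\re a$ has $b(x_0)=1$ and $b'(x_0)=0$. It is enough to bound the measure of $\{x\in I:|b|\le X\}$.

If $\beta\le1/100$, then $b''\ge-1/100-|a''+\beta a|$ as long as $b\ge0$. Integrating twice gives $b\ge1-(2\pi^2+2\pi)/100>1/2$ on $I$, so the set is empty.

If $\beta=\la^2$ with $\la>1/10$, Duhamel's formula gives on $I$
$$
|b-\cos\la(x-x_0)|\le1/10,\qquad |b'+\la\sin\la(x-x_0)|\le\la/10.
$$
So the set lies in $\{|\cos\la(x-x_0)|\le1/5\}$, at most $\la|I|$ components of which meet $I$. On the part of $I$ in each component, $b$ is monotone with $|b'|\ge\la/2$. Each therefore contributes at most $4X/\la$.
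\end{proof}

\begin{lemma}\label{mass}
Let $0\le w\in\Cc^s(\T)$. There is $c_0>0$, depending only on $w$ and $s$, with the following property. If $q\ge1$, $a$ and $I$ are as in Lemma \ref{sublevel}, and $K:=q\int_Iw\ge1/\delta$, then
$$
q\int_{\{x\in I:|a|>c_0\delta A\}}w\ge K/2.
$$
\end{lemma}
\begin{proof}
Apply \eqref{supavg} on subintervals of $I$ of length $l=\min(|I|,\delta)$. Since $ql^s\le\delta^{-2}\le K/l$, this gives $q\sup_Iw\ls K/l\ls K/(\delta|I|)$. By Lemma \ref{sublevel}, the integral of $qw$ over $\{x\in I:|a|\le c_0\delta A\}$ is at most $Cc_0K$. Take $c_0=1/(2C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{invariant}]
After a Fourier expansion in $y$, \eqref{resolvent} with $\kappa=1/(s+2)$ reduces to the bound $\|u\|\ls\delta^{-1}\|f\|$, uniformly in $\beta\in\Rb$, for solutions on $\T$ of
$$
-u''+iVu-\beta u=f.
$$
Normalize so that $\max|u|=|u(x_0)|=1$. It suffices to show $\|f\|\gtrsim\delta$.

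For large $q$ there is an interval $I=[x_0,x_1]$ with $\int_IV=1/\delta$. As in \eqref{damp}, $\int V|u|^2\ls\|f\|$. By Cauchy--Schwarz,
$$
\int_I|u''+\beta u|\ls\|f\|+(\|f\|/\delta)^{1/2}.
$$
If the left side exceeds $1/100$, then $\|f\|\gtrsim\delta$. Otherwise Lemma \ref{mass} applies, and $\|f\|\gtrsim\int_IV|u|^2\ge c_0^2\delta/2$.
\end{proof}

\section{Proof of the general estimate, Theorem \ref{main}}\label{mainsec}
Fix a small ball $\omega$ on which $W$ is bounded below by a positive constant. Call a unit vector \emph{trapped} if some geodesic in that direction misses $\omega$. Geodesics of irrational slope are dense, and those parallel to a primitive $p\in\Zb^2$ pass within $\pi/|p|$ of every point. So there are finitely many trapped directions $\theta_1,\dots,\theta_J$, all rational, and $J\ge2$ since $\omega$ is small.

For a small $\eta>0$ set
$$
\nu=\min(s,2),\qquad \kappa=\max\left(\tfrac1{s+2},\,1-s-\eta\right),\qquad K=q^\kappa,
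$$
$$
V_1=q^{1-\nu+3\eta},\qquad V_2=q^{1-\nu/2+3\eta}.
$$
Note that $K\ge1/\delta$ and $\kappa<1$. Fix $\eta$ so small that
\begin{equation}\label{params}
V_1K^{-1/(5J)}=o(K),\qquad V_2\left(q^{-1/4}+q^{-1/2}V_2^{1/2}\right)\ls K^{3/2}.
\end{equation}
The first condition holds if $20J(s+2)\eta<1$, because $1-\nu\le\kappa+\eta$. The second holds for small $\eta$ provided
$$
\max\left(\tfrac1{s+2},1-s\right)>\max\left(\tfrac12-\tfrac\nu3,\tfrac23-\tfrac\nu2\right).
$$
This is clear for $s=0$ and for $s\ge2$. For $0<s<2$ it follows from $\frac1{s+2}>\frac12-\frac s4$ and $\frac23-\frac s2=\frac13(1-s)+\frac23(\frac12-\frac s4)$.

Since $1-s\le\frac1{s+2}$ exactly when $s\ge s_*$, both parts of Theorem \ref{main} follow from \eqref{resolvent} with this $\kappa$. Suppose that \eqref{resolvent} fails. Then along a sequence $q\to\infty$ there are $u$, $f$ and $\e$ with
$$
Pu=f,\qquad\|u\|=1,\qquad\|f\|\le\e,\qquad q^{-1}\le\e=o(1/K).
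$$
From \eqref{damp} and $V\ls q$,
\begin{equation}\label{basic}
\int V|u|^2\le\e,\qquad\|Hu\|\ls(q\e)^{1/2},\qquad\|u\|_{L^2(\omega)}\ls(\e/q)^{1/2}.
\end{equation}

\subsection{Damping Estimate}
Say that a $q$ dependent kernel $\Kc$ on $\Rb^2$ has \emph{scale} $\rho$ if $\|\Kc\|_{L^1}\ls1$ and $\int_{|z|>q^{c}\rho}|\Kc|=O(q^{-\infty})$ for every $c>0$. This property is preserved by absolute values, reflections and convolutions. The next lemma shows that the damping estimate survives convolution wherever $V$ is large enough.

\begin{lemma}\label{convolve}
If $\Kc$ has scale $q^{-1}$ and $j=1$, or scale $q^{-1/2}$ and $j=2$, then
$$
\int_{\{V>V_j\}}V\,(|\Kc|*|u|)^2\ls\e.
$$
\end{lemma}
\begin{proof}
Let $\rho$ be the scale, so $V_j=q^{1+3\eta}\rho^\nu$. If $V(z)>V_j$ and $|z-z'|\le q^\eta\rho$, then \eqref{slow} gives $V(z)\le2V(z')+Cq^{-\eta}V_j$. Hence $V(z)\le4V(z')$ for large $q$. By Cauchy--Schwarz, the integral is at most $C\int V|u|^2+O(q^{-\infty})$.
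\end{proof}

\subsection{Propagation Estimate}
Write $D=-i\nabla$. Let $\chi\in C^\infty(\T^2)$ and $m\in C_0^\infty(\Rb^2\setminus0)$. Suppose that the geodesic $z+t\zeta$ meets $\omega$ for every $(z,\zeta)\in\supp\chi\times\supp m$. Semiclassical propagation of singularities \cite[Theorem E.47]{DZ19}, applied to $-q^{-2}H$, states that
\begin{equation}\label{prop}
\|\chi\, m(D/q)u\|\ls\|u\|_{L^2(\omega)}+q^{-1}\|Hu\|+O(q^{-\infty})\|u\|.
\end{equation}
By \eqref{basic} the right side is $O((\e/q)^{1/2})$. Also, if $b$ is uniformly bounded and supported in $\{||\zeta|^2-q^2|\ge cq\}$, Plancherel's theorem gives
\begin{equation}\label{ell}
\|b(D)u\|\ls q^{-1}\|Hu\|\ls(\e/q)^{1/2}.
\end{equation}

Choose $m_j\in C_0^\infty(\Rb^2)$ equal to $1$ near $\theta_j$, with small disjoint supports. Split $1-\sum m_j$ into a piece supported in a thin annulus about the unit circle and a piece vanishing near that circle. Then \eqref{prop} and \eqref{ell} give
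\begin{equation}\label{split}
u=\sum_{j=1}^Jm_j(D/q)u+O_{L^2}((\e/q)^{1/2}).
\end{equation}

Any one trapped direction can be made vertical by passing to a cover, as is usual in this subject \cite{BZ12,Sun23}. If $\theta_j=p/|p|$ with $p\in\Zb^2$, let $M$ be the matrix with columns $(p_2,-p_1)$ and $(p_1,p_2)$. The map $u\mapsto u\circ M$ preserves $L^2(\T^2)$ norms. It replaces $(q,W,f)$ by $(|p|q,\,|p|W\circ M,\,|p|^2f\circ M)$, and it rotates the directions so that $\theta_j$ becomes $(0,1)$. This changes only constants in the estimates.

In the next two subsections, then, $\theta_j=(0,1)$ and $m=m_j$. If $\supp m$ is small enough, \eqref{prop} provides an interval $I_0$ and a cutoff $\chi(x)$, equal to $1$ near $I_0$, with
\begin{equation}\label{strip}
\|\chi(x)m(D/q)u\|\ls(\e/q)^{1/2}.
\end{equation}

\subsection{Elliptic Estimate}
Let $k$ be an integer nearest to $q$ and let $\beta=q^2-k^2$. If $|\beta|\le q/100$, set
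$$
\la_*=q^{1/2}/4,\qquad a(x)=\frac1{2\pi}\int u(x,y)e^{-iky}\,dy.
$$
Otherwise set $\la_*=q^{1/2}/100$ and $a=0$. Fix an even $\psi\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Define $r_e$ and $r$ by
\begin{equation}\label{decomp}
m(D/q)u=a(x)e^{iky}+r_e+r,\qquad r=(1-\psi(D_x/\la_*))\,m(D/q)u.
\end{equation}

\begin{lemma}\label{elliptic}
The estimates $\|r_e\|^2\ls\e/q$, $\|a'\|\ls q^{1/2}$ and $\int_{\{V>V_2\}}V|a|^2\ls\e$ hold.
\end{lemma}
\begin{proof}
Every positive integer $n\ne k$ has $|n^2-q^2|\ge q/2$. So in both cases $r_e$ is obtained from $u$ by a bounded Fourier multiplier supported in $\{|\xi^2+n^2-q^2|\ge cq\}$, and \eqref{ell} applies.

Next, $\|a''+\beta a\|\ls\|Hu\|$, so integration by parts gives $\|a'\|^2\ls q$.

Finally, $ae^{iky}+r_e=\psi(D_x/\la_*)m(D/q)u$ is the convolution of $u$ with a kernel of scale $q^{-1/2}$. The last estimate follows from Lemma \ref{convolve} and $\int V|r_e|^2\ls\e$.
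\end{proof}

\subsection{High Horizontal Frequency Estimate}
The remainder $r$ is small on every vertical circle. The proof is a flux argument, in the spirit of the Morawetz multiplier estimates of \cite{DK20}.

\begin{lemma}\label{flux}
Let $R=\sup_x\|r(x,\cdot)\|_{L^2(\T)}$. Then $R\ls\e^{1/2}$ and $V_2R=o(K)$.
\end{lemma}
\begin{proof}
Let $\varphi(\xi)=(\psi(\xi/2)-\psi(\xi))1_{\xi>0}$, which is supported in $[1,4]$. Then $r=\sum r_\la$, where
$$
r_\la=\varphi(D_x/\la)m(D/q)u=\Kc_\la*u,\qquad\la=\pm2^n\la_*,\quad n\ge0,\quad|\la|\ls q.
$$
The kernels $\Kc_\la$ have scale $q^{-1/2}$, uniformly in $\la$. Set
$$
R_\la=\sup_x\|r_\la(x,\cdot)\|_{L^2(\T)},\qquad\F(x)=\im\int\overline{r_\la}\,\p_xr_\la\,dy.
$$

First, $\F$ controls $R_\la$. Take a real Schwartz function $\phi$ with $\phi(0)=1$ and $\supp\hat\phi\subset[-\frac12,\frac12]$. The function $g=\phi(\la(x-x_0))r_\la$ on $\Rb\times\T$ has horizontal frequencies $\xi$ with $\xi/\la\in[\frac12,5]$. By Bernstein's inequality and Plancherel's theorem,
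$$
\|r_\la(x_0,\cdot)\|^2\ls|\la|\|g\|^2\ls\left|\im\int\bar g\,\p_xg\right|=\left|\int_\Rb\phi(\la(x-x_0))^2\F(x)\,dx\right|.
$$
Therefore $|\la|R_\la^2\ls\sup|\F|$.

Second, $\F$ is small somewhere. By \eqref{strip} and the decay of the kernel of $\varphi(D_x/\la)$, both $r_\la$ and $\la^{-1}\p_xr_\la$ are $O((\e/q)^{1/2})$ in $L^2(I_0\times\T)$. Hence $\inf|\F|\ls|\la|\e/q\ls\e$.

Third, $\F$ varies little. Since $\F'=\im\int\overline{r_\la}Hr_\la\,dy$ and $Hr_\la=\Kc_\la*(iVu-f)$,
$$
\int|\F'|\,dx\ls\e R_\la+\int\big(|\Kc_\la(-\,\cdot)|*|r_\la|\big)V|u|.
$$
On $\{V>V_2\}$ use $|r_\la|\le|\Kc_\la|*|u|$. By Lemma \ref{convolve} and \eqref{basic}, this set contributes $O(\e)$ to the last integral. On its complement $V\ls V_*:=\min(V_2,q)$, so the complement contributes $O((V_*\e)^{1/2}R_\la)$.

As $V_*\ge1$, the three steps give $|\la|R_\la^2\ls\e+(V_*\e)^{1/2}R_\la$. That is,
$$
R_\la\ls\e^{1/2}\left(|\la|^{-1/2}+|\la|^{-1}V_*^{1/2}\right).
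$$
Summing in $\la$ yields $R\ls\e^{1/2}(q^{-1/4}+q^{-1/2}V_*^{1/2})\ls\e^{1/2}$. By \eqref{params}, $V_2R\ls\e^{1/2}K^{3/2}=o(K)$.
\end{proof}

\subsection{Combination of Estimates}
For each $j$ let $U_j$ be the term $ae^{iky}$ in \eqref{decomp}. It is a Fourier projection of $u$, so it is well defined in the original coordinates. By \eqref{split} and Lemmas \ref{elliptic} and \ref{flux},
\begin{equation}\label{structure}
u=\sum_{j=1}^JU_j+O_{L^2}(\e^{1/2}),\qquad\|(\nabla-iq\theta_j)U_j\|\ls q^{1/2}.
\end{equation}
After passing to a subsequence and relabeling, $\|U_1\|\gtrsim1$. Change coordinates so that $\theta_1=(0,1)$ and $U_1=a(x)e^{iky}$.

Let $x_0$ be a maximum point of $|a|$, so $|a(x_0)|\gtrsim1$. Since $K=o(q)$, there is an interval $I=[x_0,x_1]$ with $\int_{I\times\T}V=K$. The function $a''+\beta a$ is the $k$th Fourier coefficient in $y$ of $iVu-f$. Hence
$$
\int_I|a''+\beta a|\ls(K\e)^{1/2}+\e=o(1).
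$$
So Lemmas \ref{sublevel} and \ref{mass} apply, with $w=\int W\,dy$. They give, for some $c>0$,
\begin{gather}
|\{x\in I:|a(x)|\le X\}|\ls X\quad\text{for all }X>0,\label{asmall}\\
\int_ZV\ge K/2,\qquad\text{where }Z=\{(x,y)\in I\times\T:|a(x)|>c\delta\}.\label{half}
\end{gather}
One more lemma is needed, to limit the cancellation between different directions.

\begin{lemma}\label{turan}
If $Y=K^{-1/5}$, then $|\{z\in I\times\T:|u(z)|\le Y^2\}|\ls Y^{1/J}$.
\end{lemma}
\begin{proof}
By \eqref{asmall} it suffices to bound the measure of $B=\{|u|\le Y^2,\ |U_1|\ge Y\}$. Choose a unit vector $\mathbf n$ for which the numbers $\tau_j=\theta_j\cdot\mathbf n$ are distinct. Set $p_z(t)=\sum_jU_j(z)e^{i\tau_jt}$. By \eqref{structure} and $q^{-1}\le\e$, both
$$
u(z+t\mathbf n/q)-p_z(t)\qquad\text{and}\qquad U_1(z+t\mathbf n/q)-e^{i\tau_1t}U_1(z)
$$
are $O(\e^{1/2})$ in $L^2(\T^2\times[0,1])$. So both are at most $Y^2$ in modulus outside a set of $(z,t)$ of measure $O(\e Y^{-4})=O(Y)$. Outside that set, $z+t\mathbf n/q\in B$ implies $|U_1(z)|\ge Y/2$ and $|p_z(t)|\le4Y|U_1(z)|$.

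The Tur\'an--Nazarov inequality \cite{Naz93} states that
$$
\sup_{[0,1]}|p_z|\le(C/|E|)^{J-1}\sup_E|p_z|
$$
for every $E\subset[0,1]$ of positive measure. Also $|U_1(z)|\ls\sup_{[0,1]}|p_z|$, since the $\tau_j$ are fixed and distinct. So for each $z$ the remaining $t$ have measure $O(Y^{1/J})$. To conclude, note that $|B|=\int_{\T^2}\int_0^11_B(z+t\mathbf n/q)\,dt\,dz$.
\end{proof}

Now cover $Z$ by four sets. Note that $\e\delta^{-2}\le\e K^2=o(K)$.
\begin{enumerate}
\item On $Z\cap\{V>V_2\}$, Lemma \ref{elliptic} bounds the integral of $V$ by $C\e\delta^{-2}=o(K)$.
\item On $Z\cap\{V>V_1,\ |r|\le|a|/2\}$, \eqref{decomp} gives $c\delta\le2(|m(D/q)u|+|r_e|)$. The kernel of $m(D/q)$ has scale $q^{-1}$. So by Lemmas \ref{convolve} and \ref{elliptic} the integral of $V$ is again at most $C\e\delta^{-2}$.
\item By Chebyshev's inequality in $y$ and \eqref{asmall}, the set $Z\cap\{V\le V_2,\ |r|>|a|/2\}$ has measure at most
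$$
\int_I\min\left(2\pi,\frac{4R^2}{|a(x)|^2}\right)dx\ls R.
$$
The integral of $V$ over it is $O(V_2R)=o(K)$, by Lemma \ref{flux}.
\item On $Z\cap\{V\le V_1\}$, separate $|u|\le Y^2$ from $|u|>Y^2$. By Lemma \ref{turan} and \eqref{basic}, the integral of $V$ is at most $CV_1Y^{1/J}+\e Y^{-4}$. This is $o(K)$ by \eqref{params}.
\end{enumerate}
Thus $\int_ZV=o(K)$, which contradicts \eqref{half}. This proves Theorem \ref{main}, and with it Theorem \ref{smooth}. \qed

\section{Proof of the lower bound, Theorem \ref{counter}}\label{countersec}
The quasimodes are standing waves in a strip. Reflecting such a wave at a wall of thickness $h\simeq q^{-1/2}$ produces the resolvent growth $q^{1/2}$. Here the reflection is spread over a much thicker layer. Auxiliary waves cancel the standing wave to high order on an array of small boxes in this layer, and the damping is placed on those boxes.

Behind the layer, the auxiliary waves are removed by damping placed along nodal lines. That step is modeled on the Borrmann effect in X-ray diffraction, in which absorbers at the nodes of a standing wave absorb very little.

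\subsection{A criterion for resolvent growth}
The following lemma removes the need to match the phases of $Hu$ and $iVu$.

\begin{lemma}\label{criterion}
Suppose $0\le W\le1$ and $W\ge1/2$ on a strip $I_0\times\T$. Let $k\ge2$ be an integer, and let $q^2=k^2+\beta$ with $0\le\beta\le k$. Suppose $u\in H^2(\T^2)$ and
$$
Hu=G+f_++f_-+f_0,
$$
where $f_+$ contains only the modes $e^{iny}$ with $|n|>k$, and $f_-$ only those with $|n|<k$. Then $N=1+\|P^{-1}\|$ satisfies
$$
\|u\|\le CN^{1/2}\left(\|V^{1/2}u\|+\|V^{-1/2}G\|+q^{-1/2}\|f_+\|+\|f_-\|\right)+N\|f_0\|,
$$
where $C$ depends only on $I_0$.
\end{lemma}
\begin{proof}
Let $w=(P^*)^{-1}u/\|u\|$, so that $\|u\|=\langle Pu,w\rangle$ and $\|w\|\le N$. By \eqref{damp}, $\|V^{1/2}w\|\le N^{1/2}$, and hence $\|Hw\|\ls(qN)^{1/2}$. Let $w_\pm$ be the parts of $w$ with $|n|>k$ and $|n|<k$.

For $|n|>k$ one has $n^2-q^2\ge q$, so $\|w_+\|\ls q^{-1/2}N^{1/2}$. For $|n|<k$ one has $q^2-n^2\ge q$. By Duhamel's formula, the Fourier coefficient $w_n(x)$ differs from a solution of $\phi''+(q^2-n^2)\phi=0$ by $O(q^{-1/2}\|(Hw)_n\|)$. Such a $\phi$ is bounded by a multiple of its $L^2(I_0)$ norm. Summing in $n$,
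$$
\|w_-\|\ls\|w\|_{L^2(I_0\times\T)}+q^{-1/2}\|Hw\|\ls N^{1/2}.
$$
Now pair $Pu=iVu-G-f_+-f_--f_0$ with $w$.
\end{proof}

The next three subsections prove the following proposition. Constants in it and in its proof may depend on $\ell_0$.

\begin{proposition}\label{quasi}
Fix $0<\ell_0\le1/2$. For each large integer $\La$ there are an integer $k$, a number $q=(k^2+\beta)^{1/2}$, a closed set $S\subset\{|x|\le4\ell_0\}$ and $u\in H^2(\T^2)$ supported in $\{|x|\le4\ell_0\}$, such that
$$
0<\beta\ls1,\qquad\La^{80}\ls q\ls\La^{200},\qquad\|u\|\gtrsim1.
$$
Moreover $Hu=G+f_++f_-+f_0$, with $f_\pm$ as in Lemma \ref{criterion} and $\supp G\subset S$. If $S'$ is the $q^{-2}$ neighborhood of $S$, then
\begin{equation}\label{cost}
q\|u\|^2_{L^2(S')}+q^{-1}\|G\|^2+q^{-1}\|f_+\|^2+\|f_-\|^2+\|f_0\|\ls(q\La)^{-1/2}.
\end{equation}
\end{proposition}

\subsection{The standing wave and the auxiliary waves}
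\emph{Parameters.} For $1\le m\le10$ and $j\in\{-1,0,1\}$ set
$$
n_{mj}=m^2\La^2+mj,\qquad\xi_{mj}=m\La+\frac j{2\La}=\sqrt{n_{mj}}+O(\La^{-3}).
$$
Apply Dirichlet's approximation theorem to the thirty numbers $\La^{40}\sqrt{n_{mj}}/2\pi$. It gives $L\in[\La^{40},\La^{100}]$ with $L\sqrt{n_{mj}}\in2\pi\Zb+O(\La^{-2})$ for all $m,j$. Let
$$
k=\lceil L^2/(2\ell_0^2)\rceil,\qquad h=(2k)^{-1/2},\qquad\ell=hL=\ell_0+o(1).
$$
Then $\La^{-100}\ls h\ls\La^{-40}$. As $\beta$ will be bounded, $q\simeq h^{-2}$, and the right side of \eqref{cost} is comparable to $h\La^{-1/2}$. Also set
$$
\sigma=\La^{-1/6},\qquad\mu=\La^{-8},\qquad b=h\La^5,\qquad X=(\ell-|x|)/h.
$$
The \emph{layer} is the set $0\le X\le\pi\La$. All functions of $x$ below are even.

\emph{The force in the layer.} Rescale a fixed bump function to obtain an even, smooth, $2\pi$ periodic $\gamma\ge0$ with mean $1$, supported within $\sigma$ of $2\pi\Zb$. Its Fourier coefficients satisfy $|\hat\gamma(n)|\le C_M(1+\sigma|n|)^{-M}$ for all $M$. Let
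$$
\Gamma(y)=c\,\gamma(y)\gamma(\La^2y)=\sum_n\Gamma_ne^{-iny},
$$
where $c=1+o(1)$ is chosen so that $\Gamma_0=1$. The $\Gamma_n$ are real, and
$$
\|\Gamma\|_{L^\infty}\le\sum|\Gamma_n|\ls\sigma^{-2},\qquad\sum_{|n|>\La^3}|\Gamma_n|=O(\La^{-\infty}).
$$
Define
$$
p(X)=\frac1{2\La}\cos\Big(\frac X{2\La}\Big)1_{[0,\pi\La]}(X),\qquad g(x)=h^{-1}p(X)\gamma(\La X),
$$
and $G_1=g(x)\Gamma(y)\cos ky$. The function $p$ has integral $1$ and total variation $O(\La^{-1})$, while $\gamma(\La X)-1$ has a primitive of size $O(\La^{-1})$. So, uniformly in $X$,
\begin{equation}\label{primitive}
\int_0^Xp(X')(\gamma(\La X')-1)\,dX'=O(\La^{-2}).
\end{equation}
In particular $\int_0^\ell g=1+o(1)$. Since $0\le g\ls(h\La\sigma)^{-1}$ and $\Gamma\ge0$,
\begin{equation}\label{G1}
\|G_1\|^2\le\|g\|^2\|\Gamma\|^2\ls h^{-1}\La^{-1}\sigma^{-3}=h^{-1}\La^{-1/2}.
\end{equation}

\emph{The standing wave.} Write $\beta=\la_0^2$, and for $x\ge0$ set
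$$
a(x)=\mu\sin\la_0(x-\ell)+\int_x^{\infty}\frac{\sin\la_0(x'-x)}{\la_0}\,g(x')\,dx'.
$$
Then $a''+\beta a=g$, and $a'(0)=-\cos(\la_0\ell)+o(1)$ uniformly for bounded $\la_0$. By the intermediate value theorem there is $\la_0=\pi/(2\ell_0)+o(1)$ with $a'(0)=0$. This fixes $\beta$ and $q$. The even extension of $a$ is locally $H^2$, and $\|a\|_{L^2(-\ell,\ell)}\gtrsim1$. By \eqref{primitive},
\begin{equation}\label{alayer}
a=2h\La\big(1-\cos(X/2\La)\big)+O(h/\La)\quad\text{in the layer}.
\end{equation}

\emph{The auxiliary waves.} For $1\le n\le\La^3$ let $\la_n=(q^2-(k-n)^2)^{1/2}$. Then $h\la_n=\sqrt n+O(h^2\La^5)$. By the choice of $L$,
\begin{equation}\label{phase}
\cos(\la_{n_{mj}}x)=\cos(\xi_{mj}X)+O(\La^{-2})\quad\text{in the layer}.
\end{equation}
Let $\phi_m=\phi_{-m}$ be the Fourier coefficients of $(1-\cos\theta)^{10}$, normalized so that $\phi_0=1$, and set
$$
\Phi(\theta,\tau)=\sum_{|m|\le10}\phi_me^{im\theta-im^2\tau}.
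$$
Since $\p_\tau\Phi=i\p_\theta^2\Phi$ and $\Phi(\theta,0)=O(\theta^{20})$, one has $\Phi=O((|\theta|+|\tau|)^{10})$ near the origin. With $c_0=2$ and $c_{\pm1}=-1$, define
$$
r^{(1)}=2h\La\sum_{m=1}^{10}\sum_{j=-1}^1c_j\phi_m\cos(\la_{n_{mj}}x)e^{-in_{mj}y}.
$$
In the layer, \eqref{alayer} and \eqref{phase} give
\begin{equation}\label{cancel}
a+r^{(1)}=h\La\sum_{j=-1}^1c_je^{ijX/2\La}\,\Phi(\La X-jy,\La^2y)+O(h/\La).
\end{equation}
To check this, expand $\Phi$ and pair the term $(m,j)$ with the term $(-m,-j)$.

The force $G_1$ also excites other modes. Their response is
$$
r^{(2)}=\sum_{1\le n\le\La^3}\Gamma_ne^{-iny}\int_\Rb\frac{\sin\la_n|x-x'|}{2\la_n}\,g(x')\,dx'.
$$
Each integral is $O(h/\La)$. Indeed, on either half of the layer it equals $h\int E(X')p(X')\gamma(\La X')\,dX'$, where $E$, its derivative and a primitive of $E$ are uniformly bounded. Write $p\gamma=p+p(\gamma-1)$. Integrate by parts, using the total variation of $p$ for the first term and \eqref{primitive} for the second. It follows that $|r^{(2)}|\ls h\La^{-1}\sigma^{-2}=h\La^{-2/3}$.

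Set $r=r^{(1)}+r^{(2)}=\sum_{1\le n\le\La^3}r_n(x)e^{-iny}$. The $r_n$ are real, and
\begin{equation}\label{rbounds}
r_n''+\la_n^2r_n=\Gamma_ng,\qquad\sum|r_n|\ls h\La,\qquad\sum|r_n'|\ls\La^2.
\end{equation}
Let $S_1$ be the part of the layer where $\La X$, $y$ and $\La^2y$ are all within $\sigma$ of $2\pi\Zb$. It contains $\supp G_1$. By \eqref{cancel},
\begin{equation}\label{S1}
|a+r|\ls h\La\sigma^{10}+h\La^{-2/3}\ls h\La^{-2/3}\quad\text{on }S_1.
\end{equation}

\subsection{Removal of the auxiliary waves}
Fix an even cutoff $\chi(x)$ equal to $1$ for $|x|\le3\ell_0/2$ and to $0$ for $|x|\ge5\ell_0/2$. Set $F=2\chi'\p_xr+\chi''r$. By \eqref{rbounds}, $|F|\ls\La^2$ and $|\p_yF|\ls\La^5$.

On a fixed neighborhood of $\{3\ell_0/2\le|x|\le5\ell_0/2\}$ one has $\mu/2\le a\le\mu$, which is much larger than $|r|$. There one can define
$$
\vartheta=\arg(a+\chi r),\qquad\Theta=ky+\vartheta.
$$
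These are odd in $y$. They satisfy $|\vartheta|\ls h\La^9$, $|\p_y\vartheta|\ls h\La^{12}$ and $|\p_x\vartheta|\ls\La^{10}$.

Take the difference of two rescaled bump functions, symmetric about $\pi/2$ and $-\pi/2$, and normalize it. This gives a function $\Psi$, supported within $b$ of $\pi/2+\pi\Zb$, with
$$
\Psi(\Theta)=\sin\Theta+\sum_{j\ge3}\psi_j\sin j\Theta,\qquad\|\Psi\|_{L^\infty}+\sum|\psi_j|\ls1/b.
$$
Define
$$
G_2=-2(\im F)\Psi(\Theta),\qquad Q=G_2+2(\im F)\sin ky.
$$
Let $S_2$ be the set where $3\ell_0/2\le|x|\le5\ell_0/2$ and $\Theta$ is within $b$ of $\pi/2+\pi\Zb$. It contains $\supp G_2$. Since $\p_y\Theta\simeq k$, it has measure $O(b)$. Hence
\begin{equation}\label{G2}
\|G_2\|^2+\|Q\|^2\ls\La^4/b=h^{-1}\La^{-1}.
\end{equation}

\begin{lemma}\label{low}
The projection of $Q(x,\cdot)$ onto the modes $|n|\le k$ is $O(h\La^{11})$ in $L^2(\T)$, uniformly in $x$.
\end{lemma}
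\begin{proof}
The term $(\im F)(\sin\Theta-\sin ky)$ is $O(\La^2|\vartheta|)=O(h\La^{11})$. For $j\ge3$, the function $(\im F)\sin j\Theta$ is a combination of the functions $B_\pm e^{\pm ijky}$, where $B_\pm=(\im F)e^{\pm ij\vartheta}$. Their projections have norm at most
$$
\frac{\|\p_yB_\pm\|}{(j-1)k}\ls\frac{\La^5+jh\La^{14}}{jk}\ls h^2\La^5.
$$
Summing against $|\psi_j|$ gives $O(h^2\La^5/b)=O(h)$.
\end{proof}

Since $Q$ is even in $y$, its part in the modes $\pm k$ has the form $g_2(x)\cos ky$, with $g_2$ real. Let $a_2$ be the solution of $a_2''+\beta a_2=g_2$ which vanishes for $|x|\le3\ell_0/2$. By Lemma \ref{low}, $|a_2|+|a_2'|\ls h\La^{11}=o(\mu)$ for $|x|\le4\ell_0$.

Therefore $a+a_2$ has a zero $x_1=3\ell_0+o(1)$, near which its derivative is $O(\mu)$. Let $\chi_1(x)$ be an even cutoff equal to $1$ for $|x|\le x_1-h$ and to $0$ for $|x|\ge x_1$, with $\chi_1^{(j)}=O(h^{-j})$. Set
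$$
G_3=\big(2\chi_1'(a+a_2)'+\chi_1''(a+a_2)\big)\cos ky,\qquad S_3=\{x_1-h\le|x|\le x_1\}.
$$
Then $\supp G_3\subset S_3$ and $\|G_3\|^2\ls\mu^2/h$.

\subsection{Combination of Estimates}
\begin{proof}[Proof of Proposition \ref{quasi}]
Let $S=S_1\cup S_2\cup S_3$, $G=G_1+G_2+G_3$ and
$$
u=\chi_1(a+a_2)\cos ky+\chi\re(re^{iky}).
$$
The two terms of $u$ are orthogonal, so $\|u\|\gtrsim1$. By \eqref{rbounds},
$$
Hu=(g+g_2)\cos ky+G_3+g\sum_{1\le n\le\La^3}\Gamma_n\cos(k-n)y+\re(Fe^{iky}).
$$
Now use $G_1=g\sum_n\Gamma_n\cos(k-n)y$ and $\re(Fe^{iky})=\re(\bar Fe^{iky})-2(\im F)\sin ky$ to obtain
\begin{align*}
Hu-G={}&\re(\bar Fe^{iky})-g\sum_{n<0}\Gamma_n\cos(k-n)y\\
&-(Q-g_2\cos ky)-g\sum_{n>\La^3}\Gamma_n\cos(k-n)y.
\end{align*}
Put the first two terms into $f_+$, since they contain only modes of modulus greater than $k$. The third term has no modes $\pm k$, and is divided between $f_+$ and $f_-$. Let $f_0$ be the last term. By \eqref{G1}, \eqref{G2} and Lemma \ref{low},
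$$
\|G\|^2+\|f_+\|^2\ls h^{-1}\La^{-1/2},\qquad\|f_-\|^2\ls h^2\La^{22},\qquad\|f_0\|=O(\La^{-\infty}).
$$
These are the bounds required in \eqref{cost}.

It remains to estimate $u$ on $S'$. On $S_1$, \eqref{S1} gives $|u|\ls h\La^{-2/3}$. On $S_2$,
$$
u=|a+\chi r|\cos\Theta+a_2\cos ky,\qquad|\cos ky|\le b+|\vartheta|,
$$
so $|u|\ls\mu b+h^2\La^{20}\ls\mu b$. On $S_3$, $|u|\ls\mu h$. Since $|\nabla u|\ls q$, these bounds persist on the $q^{-2}$ neighborhoods of the three sets. The neighborhoods have measure $O(h\La\sigma^3)$, $O(b)$ and $O(h)$ respectively. Hence
$$
q\|u\|_{L^2(S')}^2\ls h\La^{-5/6}+h^{-2}\mu^2b^3+h\mu^2\ls h\La^{-5/6}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $s=1/2000$. Fix a smooth $W_0(x)$ with $0\le W_0\le1$, equal to $1$ on an interval and vanishing on another interval. In the latter choose disjoint intervals $[t_i-5\ell_i,t_i+5\ell_i]$, $i\ge1$. Apply Proposition \ref{quasi} with $\ell_0=\ell_i$ and a large $\La_i$, and translate by $t_i$ in $x$. This gives $q_i$, $u_i$ and sets $S^{(i)}$. Define
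$$
W=W_0+\sum_i\big(q_i^{-2}-\operatorname{dist}(z,S^{(i)})\big)_+^{s}.
$$
The terms of the sum have disjoint supports and H\"older seminorms at most $1$. So $0\le W\le1$ and $W\in\Cc^s$.

On $\supp u_i$ the damping vanishes outside the $q_i^{-2}$ neighborhood of $S^{(i)}$, and on $S^{(i)}$ it equals $q_i^{-2s}$. By Lemma \ref{criterion} and \eqref{cost}, at $q=q_i$,
$$
1+\|P^{-1}\|\ge c_i\,q_i^{1/2-2s}\La_i^{1/2}\ge c_i'\,q_i^{1/2+1/400-1/1000},
$$
where $c_i,c_i'>0$ depend only on $\ell_i$ and $W_0$. Choose each $\La_i$ so large that $q_i\ge i$ and the right side exceeds $1+q_i^{0.501}$. Then \eqref{resolvent} fails for every $\kappa<0.501$. This includes the value of $\kappa$ corresponding to $\alpha=\frac23-\frac1{3000}$.
\end{proof}

\appendix
\section{Nonnegative H\"older Functions}\label{app}
\begin{lemma}
Let $s\ge0$ and $\nu=\min(s,2)$. If $0\le W\in\Cc^s(\T^2)$, then
\begin{equation}\label{slow}
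W(z)\le2W(z')+C|z-z'|^\nu.
\end{equation}
If $0\le w\in\Cc^s(\T)$ and $I$ is an interval, then
\begin{equation}\label{supavg}
\sup_Iw\le C\left(\frac1{|I|}\int_Iw+|I|^s\right).
\end{equation}
\end{lemma}
\begin{proof}
Both statements are immediate for $s=0$. For $s>0$, Taylor's theorem gives
$$
W(z'+\zeta)+W(z'-\zeta)\le2W(z')+C|\zeta|^\nu,
$$
and \eqref{slow} follows since $W(z'-\zeta)\ge0$. On $I$, the function $w$ differs by $O(|I|^s)$ from a polynomial $T$ of degree less than $s$. Equivalence of norms on such polynomials gives $\sup_I|T|\le C|I|^{-1}\int_I|T|$, and \eqref{supavg} follows.
\end{proof}

\end{document}
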